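\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{corollary*}{Corollary}

\newcommand{\cM}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\bC}{\mathbb C}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Holomorphic $p$-forms on the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Favale, Pirola and Torelli proved that the moduli space $\cM_g$ of smooth curves has no holomorphic $1$-forms for $g\geq5$. We treat forms of higher degree. For $g\geq3$ we show that every holomorphic form on $\cM_g$ is closed, and that there are no non-zero holomorphic $p$-forms for $0<p<(17g-3)/9$, with exactly one exception: $\cM_{12}$ carries a $22$-form, unique up to scalars, which comes from the cusp form of weight $12$. In particular there are no $p$-forms for $0<p<11g/6$, and the constant $11/6$ is optimal.
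\end{abstract}

\maketitle

\section*{Introduction}

Let $\cM_g$ be the moduli stack of smooth complex projective curves of genus $g\geq3$, and let $\Mb_g=\cM_g\cup\Delta$ be its Deligne--Mumford compactification. We write $H^0(\cM_g,\Omega^p)$ for the space of all holomorphic $p$-forms on $\cM_g$. They are not assumed to be closed, or to satisfy any growth condition. For $g\geq4$, by Hartogs' theorem, they are the same as the holomorphic $p$-forms on the smooth locus $\cM_g^o$ of the coarse moduli space.

Favale, Pirola and Torelli \cite{FPT} showed that $H^0(\cM_g,\Omega^1)=0$ for $g\geq5$. Together with Naranjo \cite{FNPT}, they extended this to some coverings of $\cM_g$ and observed that the proof also works for $\cM_4$. In the introduction of \cite{FNPT} they conjecture that, for a given $p$ and large $g$, holomorphic $p$-forms on $\cM_g^o$ are closed, or even zero. We prove both versions. The first holds with no restriction on $p$ (see Theorem \ref{THM:LOG}).

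\begin{mainthm}
For $g\geq3$ and $p<3g-3$, every holomorphic $p$-form on $\cM_g$ has at most logarithmic poles along $\Delta$. Hence all holomorphic forms on $\cM_g$ are closed.
\end{mainthm}

This is a counterpart of the extension theorem of Freitag and Pommerening \cite{FP} for Siegel modular varieties. As in \cite{FPT}, the proof uses the curves in $\Delta$ which are contracted by the Satake map.

Combined with Harer stability and the theorem of Madsen and Weiss \cite{MW}, Theorem A gives the vanishing of $p$-forms for $p$ up to about $2g/3$. To go further we first study forms without poles. For $g\geq3$ it is known that $H^{p,0}(\Mb_{g,n})=0$ when $0<p\leq18$, by work of Canning, Fontanari, Larson, Payne, Willwacher and others (see \cite{Fon,CLPW1} and the references there). These results use the inductive method of Arbarello and Cornalba \cite{AC}. Starting from them, we prove the following (see Theorem \ref{THM:STABLE}).

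\begin{mainthm}
If $0<p<(17g-3)/9$, then $H^{p,0}(\Mb_{g,n})=0$ for all $n$.
\end{mainthm}

The key point is that a holomorphic form on $\Mb_{g,n}$ extends to the deformation space of a cuspidal curve, and this constrains its restriction to $\Delta_0$. An analysis of residues then gives our main result (see Theorem \ref{THM:MAIN}).

\begin{mainthm}
Let $g\geq3$ and $0<p<(17g-3)/9$. Then
\[
\dim H^0(\cM_g,\Omega^p)=
\begin{cases}1&\text{if }(g,p)=(12,22),\\ 0&\text{otherwise.}\end{cases}
\]
\end{mainthm}

Since $22=\frac{11}{6}\cdot12$, this determines the largest range of the form $0<p<cg$ in which the vanishing holds for every genus.

\begin{corollary*}
For $g\geq3$ and $0<p<11g/6$ we have $H^0(\cM_g,\Omega^p)=0$. The constant $11/6$ cannot be increased.
\end{corollary*}

In low genus we reach all degrees below the top one (see Theorem \ref{THM:LOW}).

\begin{mainthm}
For $3\leq g\leq8$ and $0<p<3g-3$ we have $H^0(\cM_g,\Omega^p)=0$.
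\end{mainthm}

One might have expected Theorem D to hold in every genus. Theorem C shows that it does not. For $g\geq9$ we leave open the degrees $(17g-3)/9\leq p<3g-3$, and we do not claim that $17/9$ is the best asymptotic constant (see Question \ref{QUE}).

\subsection*{Conventions}
Moduli spaces are smooth Deligne--Mumford stacks over $\bC$, and we use Hodge theory on them as on varieties. For a stable graph $\Gamma$, whose vertex $v$ has genus $h_v$ and valence $n_v$, we denote by $\xi_\Gamma$ the gluing map defined on $\Mb_\Gamma=\prod_v\Mb_{h_v,n_v}$. The map $\xi_0:\Mb_{h-1,n+2}\to\Mb_{h,n}$ glues the last two points, called $x$ and $y$. The cotangent line at the marking $j$ is $L_j$, with Chern class $\psi_j$. On $\Mb_g$ the Hodge class $\lambda$ is nef and $\kappa=12\lambda-\delta$ is ample. For these facts, and for the intersection theory of boundary strata, see \cite{ACG}.

\section{Extension across the boundary}

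Let $C$ be a smooth curve of genus $h\geq2$, with canonical bundle $K$. We view $C$ as a fibre of $\cM_{h,1}\to\cM_h$ and let $F_C$ be the restriction of $\Omega^1_{\cM_{h,1}}$ to it. This bundle has rank $3h-2$, and its fibre at $x$ is $H^0(K^2(x))$. Contraction with the vertical direction is the map $F_C\to K$ which takes the polar part at $x$. Its kernel is the trivial bundle with fibre $H^0(K^2)$.

We regard a section of $\bigwedge^qF_C\otimes K^{-m}$ as an expression $s(x;z_1,\dots,z_q)$. It is a section of $K^{-m}$ in $x$ and a quadratic differential in each $z_j$. It is alternating in the $z_j$, and has at most simple poles, along the divisors $x=z_j$.

\begin{lemma}\label{LEM:CURVE}
Let $s$ be a holomorphic section of $\bigwedge^qF_C\otimes K^{-m}$.
\begin{enumerate}
\item[(a)] If $m\geq1$ and $s\neq0$, then $m=1$ and $q=3h-2$.
\item[(b)] Let $m=0$, and let $\gamma(x;z_2,\dots,z_q)\in H^0(K)\otimes\bigwedge^{q-1}H^0(K^2)$ be the vertical contraction of $s$. If $q=1$, or if $\gamma$ vanishes for $x=z_2$, then $\gamma=0$.
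\end{enumerate}
\end{lemma}

\begin{proof}
Fix a general divisor $Z=z_1+\dots+z_q$. Then $s(\cdot\,;Z)\in H^0(K^{-m}(Z))$, and this space equals $H^0(K^{-m})$ as long as $q\leq h^1(K^{-m})$. In case (a) we get $(2m+1)(h-1)<q\leq3h-2$, which gives the claim. In case (b), if $q\leq h$, then $s$ has no poles and so $\gamma=0$. If $q>h$, the holomorphic differential $\gamma(\cdot\,;z_2,\dots,z_q)$ vanishes at $q-1\geq h$ general points, so it is zero.
\end{proof}

\begin{lemma}\label{LEM:NONSPLIT}
Let $C,C'$ have genera $i,g-i\geq2$, and consider the fibre $C\times C'$ of $D=\cM_{i,1}\times\cM_{g-i,1}$ over $\cM_i\times\cM_{g-i}$. Let $N$ be the normal bundle of $D\to\Mb_g$. Then the surjection $T_{\Mb_g}\to N$ does not split over $C\times C'$.
\end{lemma}

\begin{proof}
Fix $y\in C'$ and a coordinate $w$ centred at $y$. Let $e\neq0$ be the tangent vector to $\cM_{g-i,1}$ which moves $y$ with velocity $\partial_w$. A coordinate $z$ centred at $x\in C$ defines the smoothing $zw=t$. This gives a tangent vector $v(z)$ to $\Mb_g$, whose image in $N=T_xC\otimes T_yC'$ is $\partial_z\otimes\partial_w$.

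Clearly $v(cz)=c^{-1}v(z)$ for a constant $c$. Let $z'=z+az^2+\cdots$ and set $w'=wz/z'$. Then $z'w'=t$, and where $w\neq0$ we have $w'\equiv w-at$ modulo $t^2$. Therefore $v(z)=v(z')+ae$.

Suppose that $\sigma$ is a splitting. Choose a linear form $\ell$ on the tangent space of $\cM_{g-i,1}$ at $(C',y)$ with $\ell(e)=1$. For each chart $z$ of $C$ we get a holomorphic function
\[
A_z(x)=\ell\bigl(\sigma(\partial_z\otimes\partial_w)-v(z-z(x))\bigr).
\]
By the two rules above, any two charts satisfy $A_{z'}dz'-A_zdz=\frac12\,d\log(dz'/dz)$. So the Atiyah class of $K$ vanishes, which is impossible since $\deg K\neq0$.
\end{proof}

\begin{theorem}\label{THM:LOG}
For $g\geq3$ and $p<3g-3$ we have $H^0(\cM_g,\Omega^p)=H^0(\Mb_g,\Omega^p(\log\Delta))$. All holomorphic forms on $\cM_g$ are closed.
\end{theorem}

\begin{proof}
The normalization of the Satake compactification is a projective variety. It contains the coarse space of $\cM_g$ as an open set whose complement has codimension at least $2$. The direct image of $\Omega^p$ on the coarse space is reflexive, and extends to a reflexive algebraic sheaf on this variety. By Hartogs' theorem for reflexive sheaves \cite{Ser} and GAGA, every $\omega\in H^0(\cM_g,\Omega^p)$ is algebraic.

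Assume that $\omega$, as a section of $\Omega^p(\log\Delta)$, has a pole of order $m\geq1$ along $\Delta_i$. Let $D\to\Delta_i$ be the gluing map and $N$ its normal bundle. The leading term of $\omega$ is a non-zero rational section $s$ of $\Omega^p(\log\Delta)|_D\otimes N^m$, regular on the interior of $D$. We use the exact sequence
\begin{equation}\label{EQ:RES}
0\to\Omega^p_D(\log\partial D)\to\Omega^p(\log\Delta)|_D\to\Omega^{p-1}_D(\log\partial D)\to0.
\end{equation}

\emph{The case $i=1$.} Restrict $s$ to a general fibre $C$ of $\cM_{g-1,1}\times\cM_{1,1}\to\cM_{g-1}\times\cM_{1,1}$. There $N=K^{-1}$, and the outer terms of \eqref{EQ:RES} are sums of exterior powers of $F_C$. So $m=1$ by Lemma \ref{LEM:CURVE}(a). But the involution of the elliptic tail acts trivially on \eqref{EQ:RES} and by $-1$ on $N$. Hence $m$ is even, a contradiction.

\emph{The case $i\geq2$.} On a fibre $C\times C'$ we have $\Omega^1_D=F_C\oplus F_{C'}$ and $N=K_C^{-1}\boxtimes K_{C'}^{-1}$. By the K\"unneth formula and Lemma \ref{LEM:CURVE}(a), the bundle $\Omega^q_D\otimes N^m$ has sections on $C\times C'$ only if $m=1$ and $q=3g-4$, in which case it is trivial there. So $m=1$, $p=3g-4$, and $s$ is a section of $K_D\otimes N$ with no zeros on a general fibre.

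In particular $s$ maps to zero in the last term of \eqref{EQ:RES}. Thus, near the interior of $D$, the form $\omega$ is a section of $\Omega^{3g-4}(\Delta)=T_{\Mb_g}\otimes K_{\Mb_g}(\Delta)$. Its restriction to $D$ is a section of $T_{\Mb_g}\otimes K_D$ with normal component $s$. This contradicts Lemma \ref{LEM:NONSPLIT}.

\emph{The case $i=0$.} Restrict $s$ to the fibre $C$ of $D=\Mb_{g-1,2}\to\Mb_{g-1,1}$ over a general point $(C,y)$. The only other branch of $\Delta$ which meets $C$ is $\Delta_1$, at $x=y$. So $s|_C$ is holomorphic by the first case. The bundle $\Omega^p(\log\Delta)|_C$ is an iterated extension of copies of $\cO_C$ and of $K(y)$, which has degree $2g-3$. On the other hand $N^{-1}=L_x\otimes L_y$ restricts to $K(2y)$, of degree $2g-2$. Hence $s|_C=0$, a contradiction.

Finally, logarithmic forms are closed \cite[3.2.14]{Del}, and so are forms of top degree.
\end{proof}

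\section{Holomorphic forms on moduli spaces of stable curves}

Moving the $j$-th marked point defines a map of bundles $L_j^{-1}\to T_{\Mb_{h,n}}$. Let $\iota_j:\Omega^p\to\Omega^{p-1}\otimes L_j$ be the corresponding contraction. For a set $S$ of markings put $\iota_S=\prod_{j\in S}\iota_j$, which is defined up to sign. These operators commute with pullback by gluing maps. We will bound $p$ from below in terms of $2h+|S|$ whenever $\iota_S\omega\neq0$.

\subsection{Low genus and low degree}
There are no holomorphic forms of positive degree on $\Mb_{0,n}$. We need the following results, for which we refer to \cite[Theorem 1.1 and Section 3]{CLPW1}. The statement in genus $2$ rests on \cite{Pet}.

\begin{theorem}\label{THM:KNOWN}
Let $p>0$.
\begin{enumerate}
\item[(a)] For $h=1,2$, the space $H^{p,0}(\Mb_{h,n})$ is spanned by pullbacks, under forgetful maps, of forms of top degree on $\Mb_{1,p}$ and $\Mb_{2,p-3}$ respectively.
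\item[(b)] $H^{p,0}(\Mb_{1,n})=0$ unless $p=11$ or $p\geq15$. The space $H^{11,0}(\Mb_{1,11})$ is spanned by one form $\varpi\neq0$, which is alternating in the markings.
\item[(c)] $H^{p,0}(\Mb_{h,n})=0$ for $h\geq2$ and $p\leq16$.
\end{enumerate}
\end{theorem}

In genus $1$ the vectors which move the marked points are linearly dependent, because of translations. So (a) shows that, if $\omega$ has degree $p>0$ and $\iota_S\omega\neq0$, then
\begin{equation}\label{EQ:LOWGENUS}
|S|\leq p-1\quad\text{for }h=1,\qquad |S|\leq p-3\quad\text{for }h=2.
\end{equation}

\subsection{Cuspidal curves}
The next lemma is the main tool. In its proof elliptic tails are replaced by cusps, as in Schubert's compactification \cite{Sch}.

\begin{lemma}\label{LEM:CUSP}
Let $h\geq3$, $p>0$, $\omega\in H^{p,0}(\Mb_{h,n})$ and $S\subseteq\{1,\dots,n\}$. If $\iota_S\xi_0^*\omega\neq0$, then $\iota_x\iota_y\iota_S\xi_0^*\omega\neq0$.
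\end{lemma}

\begin{proof}
Let $\cC\to\cM_{h-1}$ be the universal curve. All products and symmetric powers of $\cC$ are taken over $\cM_{h-1}$. By birational invariance, $\phi=\xi_0^*\omega$ is holomorphic on $\cC^{n+2}$. It is symmetric in $x$ and $y$, so it descends to a holomorphic form on $W=\cC^n\times\Sym^2\cC$. Fix a general $(C,p_1,\dots,p_n)$.

\emph{Step 1. For general $x\in C$ there is a tangent vector $v$ to $W$ at $(C,p_1,\dots,p_n,2x)$ such that $\iota_v\phi=0$, and whose image in $H^1(T_C)=H^0(K^2)^*$ is evaluation at $x$.}

A divisor $x+y$ on $C$ defines a curve with structure sheaf $\bC+\cO_C(-x-y)$. It has a node if $x\neq y$ and a cusp if $x=y$, and these curves form a flat family over $W$. Let $B$ be the Kuranishi space of the pointed cuspidal curve at our point, and let $f$ be the classifying map from a neighbourhood in $W$ to $B$. The space $B$ is smooth, and it parametrizes stable curves outside the cuspidal locus, which has codimension $2$. So $\omega$ induces a holomorphic form $\omega_B$ on all of $B$, and $\phi=f^*\omega_B$. It is therefore enough to find $v$ in the kernel of $df$.

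Let $z$ be a coordinate centred at $x$. Let $v_1$ be the tangent vector at $u=0$ to the path $u\mapsto\{z^2=3u\}$ in $\Sym^2C$. Near its singular point, the corresponding curve is embedded in the plane by
\[
X=z^2-2u,\qquad Y=z^3-3uz,\qquad\text{with equation}\quad Y^2=X^3-3u^2X+2u^3.
\]
Modulo $u^2$ the equation is constant, and on the punctured disc we have $X=\zeta^2$, $Y=\zeta^3$ with $\zeta=z-u/z$. So the same first order deformation is obtained by regluing a disc to $C\setminus\{x\}$ via $\zeta=z-u/z$, and then forming a cusp at $\zeta=0$. This describes a second tangent vector $v_2$ to $W$, with $df(v_2)=df(v_1)$. The image of $v_1$ in $H^1(T_C)$ is zero. The image of $v_2$ is the class of $\pm z^{-1}\partial_z$, which is a non-zero multiple of evaluation at $x$. A multiple of $v_1-v_2$ is the required vector.

\emph{Step 2.} We may assume that $S$ is maximal among the subsets of $\{1,\dots,n\}$ with $\iota_S\phi\neq0$. Then $\iota_S\phi$ is killed by $\iota_1,\dots,\iota_n$. On the surface $C\times C$ where only $x$ and $y$ move, it is thus a non-zero section $\eta$ of $\Omega^q_{\cC^2}$, with $q=p-|S|$.

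We have $q>0$. Otherwise, pick $j\in S$ and restrict the $1$-form $\iota_{S\setminus j}\phi$ to the curve $C$ where only $p_j$ moves. On this curve $\Omega^1_{\cC^{n+2}}$ is the sum of $F_C$ and a trivial bundle. We would get a section of $F_C$ with non-zero vertical contraction, against Lemma \ref{LEM:CURVE}(b).

Suppose that $\iota_x\iota_y\eta=0$. Then $\iota_x\eta$ is a section of $\mathrm{pr}_1^*K\otimes\bigwedge^{q-1}H^0(K^2)$ on $C\times C$. So it does not depend on $y$, and we call it $\gamma(x)$. By symmetry $\iota_y\eta=\gamma(y)$. The pullback of $\eta$ to the diagonal is a section of $\bigwedge^qF_C$ with vertical contraction $2\gamma$.

The local vector field $e=\partial_{z(x)}+\partial_{z(y)}$ descends to $\Sym^2C$. The identity $\iota_e\eta=\gamma(x)+\gamma(y)$ holds on $W$ off the diagonal, hence also on it by continuity. Contracting with the vector $v$ of Step 1, we find that $\gamma(x;z_2,\dots,z_q)$ vanishes for $z_2=x$. By Lemma \ref{LEM:CURVE}(b), $\gamma=0$. Hence $\eta$ is a constant element of $\bigwedge^qH^0(K^2)$. By Step 1 again, it is killed by evaluation at a general point of $C$. These evaluations span $H^0(K^2)^*$ and $q>0$, so $\eta=0$. This is a contradiction.
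\end{proof}

\subsection{Degeneration and induction}

\begin{lemma}\label{LEM:DEG}
Let $h\geq3$ and $\omega\in H^{p,0}(\Mb_{h,n})$. Assume that $\iota_S\omega\neq0$ and $0<p\leq2h+|S|-2$. Then one of the following holds:
\begin{enumerate}
\item[(i)] $\iota_x\iota_y\iota_S\xi_0^*\omega\neq0$;
\item[(ii)] on some boundary divisor $\Mb_{h_1,A_1\cup x}\times\Mb_{h_2,A_2\cup y}$ with $h_1,h_2\geq1$, the form $\omega$ has a K\"unneth component of bidegree $(p_1,p_2)$, with $p_1,p_2>0$, which is not killed by $\iota_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $S$ is maximal. At a general point, $\iota_S\omega$ is then a non-zero element of $\bigwedge^{p-|S|}H^0(K^2)$. Put $b=3h-3-p+|S|$, so that $b\geq h-1$. Let $\pi:\Mb_{h,n}\to\Mb_h$ forget all markings, and let $\pi_j:\Mb_{h,n}\to\Mb_{h,1}$ forget all but the $j$-th. Represent $\kappa$ by a K\"ahler form, choose a K\"ahler form $\theta$ on $\Mb_{h,1}$, and set $\Theta=\prod_{j\notin S}\pi_j^*\theta$. We claim that
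\[
\int_{\Mb_{h,n}}\omega\wedge\overline\omega\wedge\Theta\wedge\pi^*\kappa^b\neq0.
\]
Up to a constant, the integrand is a sum of terms $|\omega\wedge\beta|^2$. Here $\beta$ is a product of $b$ covectors of $\cM_h$ and of one covector pulled back by each $\pi_j$ with $j\notin S$, all taken from unitary frames. Choose the former so that they complete $\iota_S\omega$ to a volume form of $\cM_h$, and the latter non-zero on the vertical direction. Then $\omega\wedge\beta\neq0$, and the claim follows.

By Looijenga's theorem \cite{Loo}, tautological classes of degree greater than $h-2$ vanish in the rational Chow ring of $\cM_h$. So $\kappa^b$ is a sum of classes pushed forward by the gluing maps of the boundary divisors of $\Mb_h$. Hence there are such a divisor $D$, a class $c$ on $D$, and a boundary divisor $D'$ of $\Mb_{h,n}$ obtained by distributing the markings on $D$, with
\[
\int_{D'}\omega\wedge\overline\omega\wedge\Theta\wedge\pi^*c\neq0.
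\]
At a general point of $D'$ the vectors which move the points of $S$ are independent, and they kill the last three factors. Therefore $\iota_S(\omega|_{D'})\neq0$.

If $D'$ is the non-separating divisor, Lemma \ref{LEM:CUSP} gives (i). Otherwise either (ii) holds or, up to order, $\omega|_{D'}$ has a K\"unneth component $\alpha\otimes1$ with $\iota_S\alpha\neq0$. In the last case fix, in the second factor, a curve with a non-separating node. The resulting map $\Mb_{h_1,A_1\cup x}\to\Mb_{h,n}$ factors through $\xi_0$ and pulls $\omega$ back to $\alpha$. So $\iota_S\xi_0^*\omega\neq0$, and we get (i) again.
\end{proof}

\begin{definition}
A holomorphic form $\omega$ on $\Mb_{h,n}$ is \emph{elliptic} at the marking $j$ if there is a stable graph $\Gamma$, possibly without edges, with the following properties: $j$ lies on a vertex $v$ of genus $1$, and $\xi_\Gamma^*\omega$ has a non-zero K\"unneth component of positive degree on the factor of $v$.
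\end{definition}

The $p$-forms which are not elliptic at $j$ are the common kernel of a family of linear maps. We denote this subspace by $R_j$.

\begin{proposition}\label{PROP:BOUND}
Let $h\geq1$, $p>0$ and $\omega\in H^{p,0}(\Mb_{h,n})$, and assume that $\iota_S\omega\neq0$. Put $d=17(2h+|S|)-18p$. Then:
\begin{enumerate}
\item[(a)] $d\leq6$;
\item[(b)] if $d>0$, then $\omega$ is elliptic at every marking $j\notin S$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $h=1,2$, the inequalities \eqref{EQ:LOWGENUS} give $d\leq17-p$. If $h=1$, then $p\geq11$ and (b) is trivial. If $h=2$, then $p\geq17$ and so $d\leq0$.

We proceed by induction on $h$. Let $h\geq3$ and $d>0$. By Theorem \ref{THM:KNOWN}(c) we have $17(2h+|S|-p)>p\geq17$. So $p\leq2h+|S|-2$, and Lemma \ref{LEM:DEG} applies. In case (i), the form $\xi_0^*\omega$ and the set $S\cup\{x,y\}$ have the same value of $d$, and both statements follow by induction.

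Consider case (ii), and let $\omega'$ be the K\"unneth component in question. Put $S_k=S\cap A_k$ and $d_k=17(2h_k+|S_k|)-18p_k$. Then $d=d_1+d_2$, and $\omega'$ has non-zero image in
\[
\bigl(H^{p_1,0}/\ker\iota_{S_1}\bigr)\otimes\bigl(H^{p_2,0}/\ker\iota_{S_2}\bigr).
\]
By induction $d_1,d_2\leq6$. We may assume that $d_1>0$.

Suppose that $d_2>0$ too. By (b) in lower genus, $R_x\subseteq\ker\iota_{S_1}$ and $R_y\subseteq\ker\iota_{S_2}$. So $\omega'$ has non-zero image in $(H^{p_1,0}/R_x)\otimes(H^{p_2,0}/R_y)$. This gives a stable graph with two adjacent vertices of genus $1$, on which $\omega$ has a non-zero component of positive degree at both vertices. Contract the edge between them. We find a form of positive degree on some $\Mb_{2,m}$ whose restriction to a divisor of curves with two components of genus $1$ is non-zero. Such a divisor is sent into the boundary by every forgetful map, so this contradicts Theorem \ref{THM:KNOWN}(a). Hence $d_2\leq0$, which proves (a).

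Now let $j\notin S$. By (a) applied to $S\cup\{j\}$, we have $\iota_j\iota_S\omega=0$. View $\iota_S\omega$ on the $n$-th fibre power of the universal curve. Along the compact curves where only $p_j$ moves, it is a section of a trivial bundle, hence constant. So $\iota_S\omega$ is a pullback under the map which forgets $j$. This map is a submersion at the general points of the two divisors obtained by putting $j$ in $A_1$ or in $A_2$, and it sends them onto the same divisor. Thus (ii) holds for one of them if and only if it holds for the other, with the same $S_k$ and $p_k$. So we may assume that $j\in A_1$. By induction $R_j\subseteq\ker\iota_{S_1}$. Then $\omega'$ has non-zero image in $(H^{p_1,0}/R_j)\otimes H^{p_2,0}$, and $\omega$ is elliptic at $j$.
\end{proof}

Taking $S=\emptyset$ in (a), we obtain the following.

\begin{theorem}\label{THM:STABLE}
If $0<9p<17g-3$, then $H^{p,0}(\Mb_{g,n})=0$ for all $n$.
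\end{theorem}

\section{Holomorphic forms on $\cM_g$}

\subsection{Residues}
Let $\cD_k$ be the stack of stable curves of genus $g$ with an ordered $k$-tuple of distinct nodes. It is smooth and proper, of dimension $3g-3-k$. Each of its components has a finite \'etale cover $\Mb_\Gamma$, where $\Gamma$ has $k$ edges. Let $\partial_a:\cD_k\to\cD_{k-1}$ be the map which drops the $a$-th node from the list.

We recall some consequences of the degeneration of the Hodge and weight spectral sequences \cite[3.2]{Del}. One has $H^0(\Omega^p(\log\Delta))=F^pH^p(\cM_g,\bC)$. The \emph{order} of a non-zero logarithmic $p$-form is the largest number $r$ of local branches of $\Delta$ along which it has a non-zero iterated residue. Forms of order $0$ are holomorphic on $\Mb_g$. If $r\geq1$, the $r$-fold residue is a non-zero form $\rho\in H^{p-r,0}(\cD_r)$ such that
\begin{equation}\label{EQ:GYSIN}
\rho\text{ is alternating in the nodes, and}\quad\partial_{r*}\rho=0\text{ in }H^*(\cD_{r-1}).
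\end{equation}
Conversely, the holomorphic forms satisfying \eqref{EQ:GYSIN} make up the part of type $(p,r)$ of $\mathrm{Gr}^W_{p+r}H^p(\cM_g)$, because the image of a Gysin map has no part of type $(p-r,0)$. So each of them is the residue of a logarithmic $p$-form.

In this subsection $\rho$ is the residue of a logarithmic $p$-form of order $r\geq1$. We put $q=p-r$ and $|\rho|^2=i^{q^2}\rho\wedge\overline\rho$. The next proof is a computation in the style of Garland \cite{Gar}.

\begin{lemma}\label{LEM:LAMBDA}
With $e=3g-3-p$, we have $\int_{\cD_r}|\rho|^2\lambda^e>0$.
\end{lemma}

\begin{proof}
Let $0\leq k<e$ and $A=\lambda^k\kappa^{e-1-k}$. As $\lambda$ and $\kappa$ are nef, the Hermitian form $\langle\alpha,\beta\rangle=i^{q^2}\int\alpha\wedge\overline\beta\wedge A$ on $H^{q,0}(\cD_{r+1})$ is positive semidefinite. Put $\rho_a=(-1)^a\partial_a^*\rho$ for $1\leq a\leq r+1$. A permutation of the nodes permutes these forms and multiplies all of them by its sign. Hence $P=\langle\rho_a,\rho_a\rangle$ and $Q=\langle\rho_a,\rho_b\rangle$, for $a\neq b$, do not depend on the indices.

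Let $\nu_a$ be the first Chern class of the normal bundle of $\partial_a:\cD_r\to\cD_{r-1}$. The fibre product of $\partial_r$ with itself is $\cD_r\sqcup\cD_{r+1}$. So on $\cD_r$ we have
\[
0=\partial_r^*\partial_{r*}\rho=\nu_r\,\rho+(\partial_{r+1})_*\partial_r^*\rho,
\qquad
\delta=\nu_1+\dots+\nu_r+(\partial_{r+1})_*1.
\]
The first identity gives $\int|\rho|^2\nu_rA=Q$, and by symmetry the same holds for every $\nu_a$. The second then gives
\[
\int_{\cD_r}|\rho|^2\,\delta A=rQ+P=\frac1{r+1}\Bigl\langle\sum_a\rho_a,\sum_a\rho_a\Bigr\rangle\geq0.
\]
Since $\delta=12\lambda-\kappa$, the numbers $u_k=\int|\rho|^2\lambda^k\kappa^{e-k}$ satisfy $12u_{k+1}\geq u_k$. As $\kappa$ is ample, $u_0>0$. Therefore $u_e>0$.
\end{proof}

\begin{proposition}\label{PROP:GRAPH}
There is a stable graph $\Gamma$ with $r$ edges such that the pullback $\rho_\Gamma$ of $\rho$ to $\Mb_\Gamma$ has a non-zero K\"unneth component, of multidegree $(p_v)$, for which each vertex is of one of the following types:
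\begin{enumerate}
\item[(1)] $h_v=0$, $n_v=3$ and $p_v=0$;
\item[(2)] $h_v=1$, $n_v=1$ and $p_v=0$;
\item[(3)] $h_v=1$ and $p_v=n_v$, with $n_v=11$ or $n_v\geq15$;
\item[(4)] $h_v\geq2$ and $18p_v\geq17(2h_v+n_v)-6$.
\end{enumerate}
Moreover, the neighbour of a vertex of type (2) has type (3) or (4).
\end{proposition}

\begin{proof}
By Lemma \ref{LEM:LAMBDA} we can choose $\Gamma$ with $\int|\rho_\Gamma|^2\lambda^e\neq0$. The class $\lambda$ is pulled back under a forgetful map $\Mb_\Gamma\to\prod_vB_v$. Here $B_v$ is a point, $\Mb_{1,1}$ or $\Mb_{h_v}$, according as $h_v=0$, $h_v=1$ or $h_v\geq2$. So the contraction of $\rho_\Gamma$ with the top exterior power of the vertical tangent bundle is non-zero. Take a K\"unneth component with the same property.

If $h_v=0$, then $p_v=0$, which forces $n_v=3$. If $h_v=1$, some $p_v$-form on $\Mb_{1,n_v}$ survives $n_v-1$ of the contractions $\iota_j$. By \eqref{EQ:LOWGENUS} and Theorem \ref{THM:KNOWN}(b), $v$ has type (2) or (3). If $h_v\geq2$, some $p_v$-form survives all the $n_v\geq1$ contractions, and Proposition \ref{PROP:BOUND}(a) applies.

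Two vertices of type (2) cannot be adjacent, as $g\geq3$. Suppose that an edge joins vertices of types (1) and (2). Number it last and contract it. We get an \'etale map $\Mb_{1,2}\times Y\to\cD_{r-1}$, where $Y$ is the product of the other factors. Neither $\Mb_{1,2}$ nor its two boundary divisors carry holomorphic forms of positive degree. So the component of the relation \eqref{EQ:GYSIN} in $H^2(\Mb_{1,2})\otimes H^{q,0}(Y)$ reads
\[
\delta_0\otimes\rho'+\delta_1\otimes\rho_\Gamma=0
\]
for some $\rho'$. The two boundary classes $\delta_0,\delta_1$ are independent in $H^2(\Mb_{1,2})$. Hence $\rho_\Gamma=0$, a contradiction.
\end{proof}

We call \emph{tails} the vertices of type (2). We call \emph{star} the graph of genus $12$ in which a central vertex of genus $1$ is joined to eleven univalent vertices of genus $1$.

\subsection{A form in genus twelve}
Recall the form $\varpi$ on $\Mb_{1,11}$ from Theorem \ref{THM:KNOWN}(b). It corresponds to the cusp form of weight $12$. Label the markings by $1,\dots,10,x$, and consider the gluing maps
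\[
\xi_0:\Mb_{1,\{1,\dots,10,x,y\}}\to\Mb_{2,10},\qquad
\xi_1:\Mb_{1,\{1,\dots,10,x\}}\times\Mb_{1,\{y\}}\to\Mb_{2,10}.
\]
On the source of $\xi_0$, let $\varpi_x$ be the pullback of $\varpi$ under the map which forgets $y$. Let $\varpi_y$ be obtained from it by exchanging $x$ and $y$. Put $\alpha_0=\xi_{0*}\varpi_x$ and $\alpha_1=\xi_{1*}(\varpi\otimes1)$.

The following relation accounts for the group $\mathrm{Gr}^W_{13}H_c^{14}(\cM_{2,10})\neq0$ computed in \cite[Theorem 1.2]{CLPW2}. We give a direct proof.

\begin{lemma}\label{LEM:RELATION}
We have $\alpha_0+24\alpha_1=0$ in $H^{12,1}(\Mb_{2,10})$.
\end{lemma}

\begin{proof}
The stack $\Mb_{2,10}$ has dimension $13$, and $H^{11,0}(\Mb_{2,10})=0$. So $H^{12,1}$ is primitive, and the Hermitian form $(\alpha,\beta)=\int\alpha\wedge\overline\beta\,\big/\int\varpi\wedge\overline\varpi$ is definite on it. We compute this form with the excess intersection formula. Being of top degree, $\varpi$ restricts to zero on the boundary of $\Mb_{1,11}$.

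The only contribution to $(\alpha_1,\alpha_1)$ is that of the normal bundle, namely $-\int_{\Mb_{1,1}}\psi=-1/24$. The only contribution to $(\alpha_0,\alpha_1)$ comes from the component $\Mb_{1,11}\times\Mb_{0,3}$ of the fibre product, where the unmarked tail is nodal. It equals $1$.

For $(\alpha_0,\alpha_0)$, let $\delta_A$ be the divisor of $\Mb_{1,12}$ where the markings of $A$ lie on a rational tail. The form $\varpi_x$ restricts to zero on all boundary divisors except the eleven $\delta_{\{y,j\}}\simeq\Mb_{1,11}$, with $j\in\{1,\dots,10,x\}$. The only boundary divisor on which both $\varpi_x$ and $\varpi_y$ are non-zero is $\delta_{\{x,y\}}$, and there they agree. In genus $1$ one has $\psi_j=\frac1{12}\delta_0+\sum_{A\ni j}\delta_A$. So the normal bundle contributes
\[
-\int(\psi_x+\psi_y)(\varpi_x+\varpi_y)\wedge\overline{\varpi}_x\Big/\int\varpi\wedge\overline\varpi=-(1+11+1+1)=-14.
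\]

The remaining terms come from a second non-separating node, with an ordering of its branches. On $\delta_{\{x,y\}}$ the second node is separating, so only the ten divisors $\delta_{\{y,j\}}$ with $j\neq x$ contribute. There the glued curve consists of a curve $E$ of genus $1$ and a rational bridge which carries $j$ and meets $E$ at $x$ and at another point $u$. Cut the curve at $u$. If the branch on $E$ is the one forgotten, we land in the boundary of $\Mb_{1,11}$ and get $0$. If the branch on the bridge is forgotten, we get $\varpi$ with the markings $x$ and $j$ exchanged, which contributes $-1$. Hence $(\alpha_0,\alpha_0)=-14-10=-24$.

The square of $\alpha_0+24\alpha_1$ is therefore $-24+48-24=0$, and the class vanishes.
\end{proof}

\begin{proposition}\label{PROP:TWELVE}
There is a non-zero holomorphic $22$-form on $\cM_{12}$.
\end{proposition}

\begin{proof}
It is enough to find a non-zero $\rho\in H^{11,0}(\cD_{11})$ satisfying \eqref{EQ:GYSIN}. Let $X=\{x_1,\dots,x_{11}\}$ and $Y=\{y_1,\dots,y_{11}\}$. Consider
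\[
Z=\bigsqcup\ \Mb_{1,X\cup Y_0}\times\Mb_{1,Y_1}\times\dots\times\Mb_{1,Y_m}.
\]
The union is over all subsets $Y_0\subseteq Y$ and all partitions of $Y\setminus Y_0$ into $m\geq0$ unordered non-empty blocks. Gluing $x_k$ to $y_k$ for all $k$ gives a stable curve of genus $12$ with eleven ordered nodes. This defines a finite \'etale map $f$ from $Z$ to a union of components of $\cD_{11}$.

On each component of $Z$, let $\widetilde\rho$ be $24^m$ times the pullback of $\varpi$ from $\Mb_{1,X}$. Set $\rho=f_*\widetilde\rho$. This form is alternating because $\varpi$ is. It is non-zero on the component of the star, over which lies only the component of $Z$ with $m=11$.

Let $X'=X\setminus\{x_{11}\}$. Define $Z'$ in the same way as $Z$, using subsets $Y_0'$ of $Y\setminus\{y_{11}\}$ and taking $\Mb_{2,X'\cup Y_0'}$ as first factor. Then $\partial_{11}\circ f$ factors through the map $\tau:Z\to Z'$ which glues $x_{11}$ to $y_{11}$. We show that $\tau_*\widetilde\rho=0$.

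Fix a component of $Z'$, given by a set $Y_0'$ and $m'$ blocks. The components of $Z$ which map to it are the following.
\begin{itemize}
\item One has $Y_0=Y_0'\cup\{y_{11}\}$ and $m=m'$. On it, $\tau$ is the non-separating gluing map of the first factor.
\item For each $T\subseteq Y_0'$, one has $Y_0=Y_0'\setminus T$ and the extra block $T\cup\{y_{11}\}$, so that $m=m'+1$. On it, $\tau$ attaches a curve of genus $1$ carrying the markings of $T$.
\end{itemize}
These are exactly the gluing maps which lie over $\xi_0$ and $\xi_1$, respectively, for the forgetful map $\pi:\Mb_{2,X'\cup Y_0'}\to\Mb_{2,X'}$. Therefore, on our component,
\[
\tau_*\widetilde\rho=24^{m'}\,\pi^*(\alpha_0+24\alpha_1)\otimes1,
\]
which is zero by Lemma \ref{LEM:RELATION}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{THM:MAIN}
Let $g\geq3$ and $0<9p<17g-3$. Then $H^0(\cM_g,\Omega^p)=0$ unless $(g,p)=(12,22)$, in which case it has dimension $1$.
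\end{theorem}

\begin{proof}
Let $\omega\neq0$ be a holomorphic $p$-form. It is logarithmic by Theorem \ref{THM:LOG}, and its order $r$ is positive by Theorem \ref{THM:STABLE}. Take $\Gamma$ and $(p_v)$ as in Proposition \ref{PROP:GRAPH}, and give each vertex the weight
\[
w_v=18p_v+9n_v-17(2h_v-2+n_v).
\]
We have $\sum p_v=p-r$, $\sum n_v=2r$ and $\sum(2h_v-2+n_v)=2g-2$. Hence
\[
\sum_vw_v=18p-34g+34<28.
\]
The weights of the four types are $10$, $-8$, $10n_v$ and at least $9n_v+28$. Transfer the weight of each tail to its neighbour. If $v$ has $k_v$ adjacent tails, its new weight is
\[
10\ \text{ in type (1)},\qquad 10n_v-8k_v\geq22\ \text{ in type (3)},\qquad\text{at least }n_v+28\ \text{ in type (4)}.
\]
These numbers are positive and their sum is less than $28$. So type (4) does not occur. If type (3) did not occur either, $\Gamma$ would consist of $2g-2\geq4$ vertices of type (1), of total weight at least $40$. Thus there is a vertex $v$ of type (3), and all other vertices are tails. The inequality $10n_v-8k_v<28$ forces $n_v=k_v=11$. So $\Gamma$ is the star, $g=12$, $r=11$ and $p=22$.

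For $(g,p)=(12,22)$ we have also shown that taking the residue on the star is injective. It takes values in $H^{11,0}(\Mb_{1,11}\times\Mb_{1,1}^{\,11})=\bC\varpi$. Proposition \ref{PROP:TWELVE} completes the proof.
\end{proof}

The Corollary in the Introduction follows: for $g\geq3$, an integer $p<11g/6$ satisfies $9p<17g-3$, and the exceptional pair has $p=11g/6$.

\subsection{Low genus}

\begin{theorem}\label{THM:LOW}
For $3\leq g\leq8$ and $0<p<3g-3$ we have $H^0(\cM_g,\Omega^p)=0$.
\end{theorem}

\begin{proof}
The spaces $\Mb_{h,n}$ with $h\geq2$ and $2h+n\leq16$ are unirational (see \cite{Log,CF} and \cite[Table 1]{KT}), so they have no holomorphic forms of positive degree. By Theorem \ref{THM:LOG}, a non-zero $p$-form on $\cM_g$ is then logarithmic of positive order. Take $\Gamma$ as in Proposition \ref{PROP:GRAPH}. Since $\sum(2h_v-2+n_v)\leq14$, there is no vertex of type (4).

The number of tails is then $3g-3-p>0$. So there is a vertex $v$ of type (3), and necessarily $n_v=11$. There are at most three other vertices. They have type (1) or (2), and one of them is a tail. They receive at most $7$ edges from $v$, so there is a loop at $v$. Exchanging the two branches of this loop does not change the map $\Mb_\Gamma\to\cD_r$, so it fixes $\rho_\Gamma$. But it changes the sign of $\varpi$, and hence of our K\"unneth component. This is a contradiction.
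\end{proof}

We do not know any other holomorphic form of intermediate degree, which suggests the following.

\begin{question}\label{QUE}
Is $(12,22)$ the only pair $(g,p)$ with $g\geq3$, $0<p<3g-3$ and $H^0(\cM_g,\Omega^p)\neq0$?
\end{question}

\end{document}
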